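\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\pP}{\widetilde{\Pr}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\gain}{gain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Perturbation Resilient $k$-Median and $k$-Means\\ Below the Factor of Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A clustering instance is $\alpha$-metric perturbation resilient if its optimal partition survives every change of the metric by a factor of at most $\alpha$. Such instances are known to be solvable in polynomial time when $\alpha\ge2$, and this bound is tight for $k$-center. We show that it is not tight for $k$-median or $k$-means. We solve $k$-median exactly for every $\alpha>(1+\sqrt5)/2\approx1.618$, $k$-means for every $\alpha\ge1.696$, and clustering with any fixed integer power of the distances for some $\alpha<2$. The algorithm needs resilience only against exchanges of boundedly many centers. Under that weaker assumption our constants are optimal unless $P=NP$. We also prove that perturbation resilient $k$-median and $k$-means are hard for $\alpha<1+1/e$ and $\alpha<\sqrt{1+3/e}$, respectively.
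\end{abstract}

\section{Introduction}
We give an exact algorithm for perturbation resilient $k$-median and $k$-means in arbitrary metric spaces that works for resilience parameters smaller than $2$. Perturbation resilience, due to Bilu and Linial~\cite{BL} and Awasthi, Blum, and Sheffet~\cite{ABS}, expresses the idea that a meaningful clustering should not depend on the exact values of the distances.

Fix an integer $z\ge1$. An instance of \emph{$(k,z)$-clustering} consists of a finite metric space $(X,d)$ with rational distances, a set $F\subseteq X$ of admissible centers, and an integer $k\le|F|$. We look for a partition $C_1,\dots,C_k$ of $X$ that minimizes
$$\sum_{i=1}^k\ \min_{c\in C_i\cap F}\ \sum_{u\in C_i}d(u,c)^z.$$
The standard $k$-median and $k$-means problems are the cases $z=1$ and $z=2$ with $F=X$.

\begin{definition}
An $\alpha$-perturbation of $d$ is a symmetric function $d'$ with $d\le d'\le\alpha d$. An instance is $\alpha$-perturbation resilient if one partition is the unique optimum under all $\alpha$-perturbations. It is $\alpha$-metric perturbation resilient if this holds for all $\alpha$-perturbations that are metrics.
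\end{definition}
The metric condition is the weaker of the two. Both allow the optimal centers to change.

\paragraph{Known results.}
Polynomial-time algorithms for center-based objectives were found for $\alpha\ge3$ in~\cite{ABS} and for $\alpha\ge1+\sqrt2$ by Balcan and Liang~\cite{BaL}. Makarychev and Makarychev~\cite{MM} introduced metric perturbation resilience and reached $\alpha\ge2$; see also~\cite{AMM}. To our knowledge, $2$ has remained the best bound for $k$-median and $k$-means in general metrics.

Below $2$, the $k$-center problem is hard~\cite{BHW}. So is $k$-median if one assumes only center proximity~\cite{BR}, the consequence of resilience on which the algorithms above rely. Every fixed $\alpha>1$ suffices in doubling metrics when the center set is resilient~\cite{FKS}, and for perturbation resilient sum-of-radii clustering~\cite{RR}. Friggstad, Khodamoradi, and Salavatipour~\cite{FKS} showed that resilient $k$-means is hard for some unspecified $\alpha>1$, under a PCP hypothesis later proved by Paradise~\cite{Par}. Angelidakis~\cite{Ang} constructed resilient $k$-median instances with a fractional standard LP, and the golden ratio already appears in those examples.

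\paragraph{Our results.}
Let $\alpha_z$ be the unique positive root of
$$2\alpha^z=1+(1+2/\alpha)^z.$$
Then $\alpha_1=(1+\sqrt5)/2$, and $\alpha_2\approx1.6956$ is the real root of $\alpha^3=\alpha^2+2$. We have $1<\alpha_z<2$ for every $z$.

\begin{theorem}\label{thm:main}
For every fixed $z$ and $\alpha>\alpha_z$, a deterministic polynomial-time algorithm finds the optimal clustering of every $\alpha$-metric perturbation resilient instance of $(k,z)$-clustering.
\end{theorem}

The number $k$ is part of the input. The exponent of the running time depends on $\alpha$ and $z$ and is very large. The algorithm uses only a property that we call \emph{$(\alpha,r)$-local stability} (Definition~\ref{def:local}): the solution has center proximity, and under one particular perturbation it cannot be improved by exchanging at most $r$ centers. For this property, $\alpha_z$ is the exact threshold.

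\begin{theorem}\label{thm:localhard}
For every $z$, $r$, and $1<\alpha<\alpha_z$, it is NP-hard to solve instances of $(k,z)$-clustering with $F=X$ in which every optimal solution is $(\alpha,r)$-locally stable.
\end{theorem}

For perturbation resilience itself we prove somewhat smaller lower bounds.

\begin{theorem}\label{thm:hard}
Assume that NP has no randomized quasi-polynomial-time algorithms, and let $\alpha>1$. No polynomial-time algorithm solves all $\alpha$-perturbation resilient instances of $(k,z)$-clustering if $\alpha^z<1+((1+2/\alpha)^z-1)/e$. The same holds for instances with $F=X$ if $\alpha^z<1+(2^z-1)/e$.
\end{theorem}

We do not determine the exact threshold for perturbation resilience. Our results show that it is $2-\Theta(1/z)$ and confine it as follows.
\begin{center}
\begin{tabular}{lcccc}
 & hard, $F=X$ & hard, $F\subseteq X$ & new algorithm & previous algorithm\\\hline
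$k$-median & $1.367$ & $1.492$ & $1.619$ & $2$\\
$k$-means & $1.450$ & $1.585$ & $1.696$ & $2$
\end{tabular}
\end{center}

Our algorithm solves a single zero-sum game whose strategies are Sherali--Adams relaxations~\cite{SA} of clusterings. The resilient solution beats every strategy that describes another partition, much as a Condorcet winner is the only maximal lottery in an election~\cite{Fis}. To prove this we round the opposing strategy. The rounding occurs only in the analysis, so it may use the unknown optimum.

Several tools come from approximation algorithms. We compare solutions through nearest-center maps, as in analyses of local search~\cite{GT,CGHOS}, and group stars to preserve the number of centers, in the spirit of Li and Svensson~\cite{LS}. The equation for $\alpha_z$ resembles the approximation factor $(1+3^z)/2$ of Byrka et al.~\cite{BGH}, with $3$ replaced by $1+2/\alpha$.

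\paragraph{Overview.}
Section~\ref{sec:prelim} contains the definitions. Section~\ref{sec:local} derives local stability from metric perturbation resilience, and Section~\ref{sec:compare} proves the inequality that determines $\alpha_z$. Section~\ref{sec:alg} presents the algorithm, whose main lemma is proved in Section~\ref{sec:round}. Section~\ref{sec:hard} gives the lower bounds.

\section{Preliminaries}\label{sec:prelim}
We write $a=\alpha^z$ and $(t)_+=\max(t,0)$. Until Section~\ref{sec:hard}, constants in $O(\cdot)$ depend only on $\alpha$ and $z$.

\begin{definition}
A partial map $\sigma$ from $X$ to $F$ is \emph{proximal} if $d(u,\sigma(v))>\alpha\, d(u,\sigma(u))$ for all $u,v$ in its domain with $\sigma(u)\ne\sigma(v)$. A \emph{proximal solution} is a proximal map $T:X\to F$ with exactly $k$ values, called the $T$-centers.
\end{definition}
This is the $\alpha$-center proximity property of~\cite{ABS}. It forces $T(T(u))=T(u)$.

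Given a proximal solution $S$, stretch the distances inside its clusters:
$$\ell(p,f)=\begin{cases}a\,d(p,f)^z&\text{if }S(p)=S(f),\\ d(p,f)^z&\text{otherwise,}\end{cases}\qquad \ell(p,U)=\min_{f\in U}\ell(p,f).$$
A \emph{move} $m=(A,B)$ closes a set $A\subseteq S(X)$ and opens a set $B\subseteq F$. It changes the cost of $p$ by
$$\Delta_p(m)=\ell\big(p,(S(X)\setminus A)\cup B\big)-\ell(p,S(p)).$$
By proximity, $S(p)$ is still the cheapest $S$-center for $p$. Hence the negative and positive parts of $\Delta_p(m)$ satisfy
$$\Delta_p^-(m)=\big(\ell(p,S(p))-\ell(p,B)\big)_+,\qquad
\Delta_p^+(m)\le\Phi_p(m):=\mathbf 1[S(p)\in A]\,\big(\ell(p,B)-\ell(p,S(p))\big)_+.$$

\begin{definition}\label{def:local}
A solution $S$ is \emph{$(\alpha,r)$-locally stable} if it is proximal and $\sum_p\Delta_p(A,B)\ge0$ whenever $|B|\le|A|\le r$.
\end{definition}
Dividing $\ell$ by $a$ shows that this property is preserved when $\alpha$ decreases.

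\begin{definition}
A \emph{pseudo-distribution} of level $L$ assigns a number $\nu(\sigma)\ge0$ to each proximal partial map defined on at most $L$ points. We require $\nu(\varnothing)=1$ and, for all $u\in X$ and all $\sigma$ defined on fewer than $L$ points,
$$\sum_{f\in F}\nu(\sigma\wedge[T(u)=f])=\nu(\sigma),\qquad \sum_{f\in F}\nu(\sigma\wedge[T(f)=f])=k\,\nu(\sigma).$$
Contradictory and non-proximal conjunctions have value $0$.
\end{definition}
For constant $L$, pseudo-distributions form a polytope $\mathcal P$ of polynomial size that contains every proximal solution. We treat $\nu$ as a random map $T$ that can be \emph{queried} at up to $L$ points. Each answer is drawn conditionally on the current \emph{view}, that is, on the partial map revealed so far.

A quantity is \emph{local} if a bounded number of adaptive queries determine it. Any bounded number of local quantities have a true joint distribution. We write $\pP$ and $\pE$ for these probabilities and expectations, and extend $\pE$ linearly. Conditioning on a local event of positive probability gives a pseudo-distribution of lower level. All numbers of queries below are bounded in terms of $\alpha$ and $z$, and we choose $L$ last so that it exceeds them.

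We also use dependent rounding~\cite{Sri}. For any numbers $q_i\in[0,1]$, there is a random set of size at most $\lceil\sum q_i\rceil$ that contains each $i$ with probability $q_i$ and each pair $i\ne j$ with probability at most $q_iq_j$. We call it a \emph{sample with marginals $q_i$}.

\section{Local Stability for Metric Perturbation Resilience}\label{sec:local}
The stretched distances need not form a metric. We show that we may use them nevertheless. The proximity statement in the next lemma was proved in~\cite{MM}.

\begin{lemma}\label{lem:local}
In an $\alpha$-metric perturbation resilient instance, let $S$ map each optimal cluster to an optimal center of that cluster. Then $S$ is $(\alpha,r)$-locally stable for every $r$.
\end{lemma}
\begin{proof}
Let $C_1,\dots,C_k$ be the optimal clusters, $c_i$ their centers, and $\mathrm{OPT}$ the optimal cost. Let $d'$ be the shortest path metric for the edge lengths $\ell^{1/z}$. Then $d\le d'\le\alpha d$, so the same partition is uniquely optimal for $d'$. Let $q_i$ be any optimal centers for $d'$. Uniqueness gives
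\begin{equation}\label{eq:vor}
d'(p,q_i)<d'(p,q_j)\qquad\text{for }p\in C_i,\ j\ne i.
\end{equation}
A shortest path from $p\in C_i$ to $q_i$ stays in $C_i$. Indeed, if it visited $u\in C_j$ with $j\neq i$, we would get $d'(p,q_j)<d'(p,u)+d'(u,q_i)=d'(p,q_i)$. Thus $d'(p,q_i)=\alpha d(p,q_i)$, and the optimal cost for $d'$ is at least $a\,\mathrm{OPT}$.

The centers $c_i$ cost at most $a\,\mathrm{OPT}$ under $d'$, so we may take $q_i=c_i$. Then (\ref{eq:vor}) reads $\alpha d(p,c_i)<d(p,c_j)$, which is proximity. Finally, every $U\subseteq F$ with $|U|\le k$ satisfies
$\sum_p\ell(p,U)\ge\sum_pd'(p,U)^z\ge a\,\mathrm{OPT}=\sum_p\ell(p,S(p))$.
\end{proof}

\section{Comparing Two Solutions}\label{sec:compare}
In Sections~\ref{sec:compare}--\ref{sec:round} we assume, as we may, that $\alpha\in(\alpha_z,2]$ is rational. Let $S$ and $T$ be proximal solutions. We define a quantity $H(S,T)$ that estimates the cost of moving from $S$ toward $T$.

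An $S$-center $c$ is \emph{matched} if $S(T(c))=c$. A $T$-center $f$ is \emph{matched} if $T(S(f))=f$. Matched centers come in pairs. Let $N$ be the number of unmatched $S$-centers plus the number of unmatched $T$-centers.

For a point $p$, write
$$c=S(p),\quad f=T(p),\quad x=d(p,c),\quad y=d(p,f),\quad s=y+\frac{x+y}\alpha,\quad s'=x+\frac{x+y}\alpha.$$
Call $p$ \emph{settled} if $T(c)=f$ and $S(f)=c$. Put $w_p=0$ if $p$ is settled and $w_p=x^z+y^z$ otherwise. Unsettled points have $w_p>0$, and all points in the cluster of an unmatched center are unsettled. If all points are settled, then $S$ and $T$ define the same partition.

Proximity and the bound $d(c,f)\le x+y$ give
\begin{align}
S(f)\ne c&\ \Longrightarrow\ \alpha x<d(p,S(f))\le s,\ \text{ and hence } y>(\alpha-1)x;\label{eq:g1}\\
T(c)\ne f&\ \Longrightarrow\ \alpha y<d(p,T(c))\le s',\ \text{ and hence } x>(\alpha-1)y.\label{eq:g2}
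\end{align}
We now choose a center to serve $p$ when $c$ is closed, and a bound $b_p$ on its cost.
\begin{enumerate}
\item[(i)] If $T(c)=f$, or if $c$ is matched and $S(f)=c$, we use $f$. Put $b_p=\ell(p,f)$.
\item[(ii)] Otherwise, if $c$ or $f$ is matched, then $S(f)\ne c$. We use $S(f)$ or $f$. Put $b_p=s^z$, which bounds both $\ell(p,S(f))$ and $\ell(p,f)$.
\item[(iii)] In the remaining case we use $T(c)$. Put $b_p=(s')^z$, which bounds $\ell(p,T(c))$ because $c$ is unmatched.
\end{enumerate}
Define
$$\loss_p=(b_p-ax^z)_+,\qquad\gain_p=(ax^z-\ell(p,f))_+,\qquad h_p(S,T)=\loss_p-\gain_p.$$
Let $H=\sum_ph_p$ and $W=\sum_pw_p$. We note for later use that
\begin{equation}\label{eq:fall}
\begin{aligned}
&\loss_p=(\ell(p,T(c))-ax^z)_+&&\text{if $p$ is settled},\\
&\loss_p,\ \gain_p,\ \ell(p,T(c))=O(w_p)&&\text{if $p$ is unsettled}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:anti}
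There is a rational constant $\gamma>0$ such that $h_p(S,T)+h_p(T,S)\le-\gamma w_p$ for all $p$.
\end{lemma}
\begin{proof}
Let $\beta=(1+2/\alpha)^z$ and $\delta=2a-1-\beta$. Since $\alpha>\alpha_z$, we have $\delta>0$. By convexity,
\begin{equation}\label{eq:conv}
s^z\le\beta\,\frac{x^z+(\alpha+1)y^z}{\alpha+2},\qquad (s')^z\le\beta\,\frac{(\alpha+1)x^z+y^z}{\alpha+2}.
\end{equation}

I. If $p$ is settled, the two terms are $a(y^z-x^z)$ and $a(x^z-y^z)$.

II. Suppose that $S(f)\ne c$ and $T(c)\ne f$. Either both directions use (ii) or both use (iii). So the two values of $b_p$ are $s^z$ and $(s')^z$ in some order. By (\ref{eq:g1}) and (\ref{eq:g2}), $s>\alpha x$ and $s>2y\ge\alpha y$. Likewise $s'>\alpha\max(x,y)$. We may therefore drop the positive parts in the losses. The gains are at least $ax^z-y^z$ and $ay^z-x^z$. The sum is at most
$$s^z+(s')^z-(2a-1)(x^z+y^z)\le-\delta w_p.$$

III. Suppose that $S(f)=c$ and $T(c)\ne f$; the last case is symmetric. Then $f$ is unmatched and $h_p(T,S)=x^z-ay^z$. By (\ref{eq:g2}), $w_p=O(x^z)$.

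If $c$ is matched, then $h_p(S,T)=a(y^z-x^z)$, and the sum is $-(a-1)x^z$. Otherwise (iii) applies. With $t=\max(x,y)$, the sum equals
$$((s')^z-ax^z)_++x^z-at^z.$$
If the first term vanishes, this is at most $-(a-1)x^z$. If not, (\ref{eq:conv}) and $\beta<2a$ give $(s')^z\le\beta x^z+a(t^z-x^z)$, and the sum is at most $-\delta x^z$.
\end{proof}

Each inequality in this section involves boundedly many values of $T$. It therefore also holds when $T$ is given by a pseudo-distribution.

\section{Clustering Algorithm}\label{sec:alg}
Put $\eps=\gamma/5$. Throughout this section and the next, $S$ is $(\alpha,r)$-locally stable for a sufficiently large constant $r$, and $T$ is given by a pseudo-distribution $\nu$. The quantities $H,W,N$ refer to the pair $(S,T)$. By the cardinality constraint, each of $S$ and $T$ has $\pE N/2$ unmatched centers in expectation.

\subsection{Two Lower Bounds on $H$}
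The first lemma is proved in Section~\ref{sec:round}.

\begin{lemma}\label{lem:many}
There is a constant $K=K(\alpha,z)$ such that $\pE N\ge K$ implies $\pE[H+\eps W]\ge0$.
\end{lemma}

\begin{lemma}\label{lem:few}
Suppose that fewer than $K$ specified centers are unmatched with probability $1$, and every other possible center is unmatched with probability $0$. Then $\pE H\ge0$.
\end{lemma}
\begin{proof}
Let $A_0$ and $B_0$ be the unmatched $S$-centers and $T$-centers. Then $|A_0|=|B_0|$. Condition on the values of $T$ on $A_0$, and then on its values on
$$A_1=A_0\cup S(T(A_0))\cup S(B_0).$$
Let $B_1$ consist of $B_0$ and the partners of the centers in $A_1\setminus A_0$. Then $|B_1|=|A_1|\le2K$.

Consider the move $(A_1,B_1)$ and the moves $(\{c\},\{T(c)\})$ for $S$-centers $c\notin A_1$. Each $S$-center is closed by exactly one of them. The move that closes $c$ opens $T(c)$, and for every $T$-center $f$ the move that closes $S(f)$ opens $f$.

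Fix $p$. The move that opens $T(p)$ has $\Delta_p^-\ge\gain_p$. Only the move that closes $S(p)$ can have $\Delta_p^+>0$. In each of the cases (i)--(iii), a center chosen for $p$ is open after this move, so $\Delta_p^+\le\loss_p$. Hence $\pE H\ge\sum_m\pE\sum_p\Delta_p(m)\ge0$.
\end{proof}

\subsection{The Game}
For a large number $\Gamma$, define the payoff
$$G(S,T)=\sum_{j=0}^K\Gamma^j\binom Nj\,(H+2\eps W).$$
Here $\binom Nj$ is the sum, over all $j$-element sets $R$ of possible centers of the two solutions, of the indicator that all members of $R$ are unmatched centers. Thus $G$ is a sum of polynomially many terms, each determined by $O(K)$ queries to the two maps. Answering these queries from two independent pseudo-distributions extends $G$ to a bilinear form on $\mathcal P\times\mathcal P$.

The algorithm has two steps.
\begin{enumerate}
\item Find $\mu\in\mathcal P$ that maximizes $\min_{\nu\in\mathcal P}G(\mu,\nu)$. After we dualize the inner minimum, this is a linear program of polynomial size.
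\item Put $p$ and $q$ in the same cluster if $T(p)=T(q)$ with probability $1$ under $\mu$.
\end{enumerate}

\begin{theorem}\label{thm:alg}
For a suitable $\Gamma$ of polynomial bit length, the algorithm returns the partition of $S$.
\end{theorem}
\begin{proof}
We first show that $G(S,\nu)\ge0$ for all $\nu\in\mathcal P$. By linearity we may assume that $\nu$ is a vertex. Put $g_i=\pE\big[\binom Ni(H+2\eps W)\big]$. Let $j\le K$ be the largest index with $\pE\binom Nj>0$. Then $g_i=0$ for $j<i\le K$.

Condition on any event of positive probability that says that $j$ specified centers are unmatched. If $j=K$, Lemma~\ref{lem:many} applies. If $j<K$, Lemma~\ref{lem:few} applies by the maximality of $j$. Summing over these events gives
$$g_j\ge\eps\,\pE\Big[\binom NjW\Big].$$
If $j=0$, we are done. Otherwise $g_j>0$, because an unmatched center is itself an unsettled point. Vertices of $\mathcal P$ have polynomial bit length. So there is a polynomial $b$ in the input size such that $g_j\ge2^{-b}$ and $|g_i|\le2^b$ for all $i$. With $\Gamma=2^{2b+1}$ we get $G(S,\nu)=\sum_{i\le j}\Gamma^ig_i\ge0$.

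Since $S\in\mathcal P$, the value of the game is nonnegative, and so $G(\mu,S)\ge0$. Also $G(S,\mu)\ge0$. The quantities $N$ and $w_p$ are symmetric in the two solutions. Applying Lemma~\ref{lem:anti} to each term yields
$$0\le G(S,\mu)+G(\mu,S)\le-(\gamma-4\eps)\,\pE_\mu W.$$
Hence every point is settled with probability $1$ under $\mu$. For settled points $p$ and $q$, we have $T(p)=T(q)$ if and only if $S(p)=S(q)$.
\end{proof}

Theorem~\ref{thm:main} follows from Lemma~\ref{lem:local} and Theorem~\ref{thm:alg}.

\section{Rounding a Pseudo-Distribution}\label{sec:round}
In this section, we prove Lemma~\ref{lem:many}. We first turn $\nu$ into moves of bounded size that nearly preserve the number of centers on average. We then combine them into moves to which local stability applies.

Write $\bar N=\pE N$ and $\bar W=\pE W$. Let $\eta$ be a small constant with $1/\eta$ an integer, and put $Q=\eta^{-3}$ and $\Lambda=4Q^2$. Constants in $O(\cdot)$ do not depend on $\eta$. The symbols $\Pr$ and $\E$ refer to the randomness of our construction.

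\subsection{Constructing the Moves}
\begin{lemma}\label{lem:moves}
There is a random finite family of moves $m=(A,B)$ with $|A|,|B|\le\Lambda$, each of which \emph{claims} a set of points, with the following properties.
\begin{enumerate}
\item[(a)] The expected number of moves with $|A|\ne|B|$ is $O(\bar N)$, and $\E\sum_m(|B|-|A|)\le O(\eta)\bar N$.
\item[(b)] In expectation, each $S$-center is closed by at most one move and each point is claimed by at most one move.
\item[(c)] For every $p$, $\ \E\sum_{m\text{ claims }p}\Delta_p^-(m)\ge\pE\gain_p-O(\eta)\pE w_p$.
\item[(d)] For every $p$, $\ \E\sum_m\Delta_p^+(m)\le\pE\loss_p+O(\eta)\pE w_p$ and $\E\sum_m\Phi_p(m)\le\pE\loss_p+O(1)\pE w_p$.
\end{enumerate}
\end{lemma}

A pseudo-distribution cannot list all centers that belong in a move. We will query the likely ones and sample the rest. Conflicts among the sampled centers will be rare.

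\paragraph{Regions.}
The \emph{exploration} of an $S$-center $c_0$ is the following fixed decision tree. It starts from the empty view, queries $c_0$, and continues only if $c_0$ is matched. For its current view $\sigma$, let $A_\sigma\ni c_0$ and $B_\sigma$ be the smallest sets such that
\begin{itemize}
\item every value $f$ of $\sigma$ with $S(f)\in A_\sigma$ lies in $B_\sigma$;
\item every queried $S$-center $c$ with $\sigma(c)\in B_\sigma$ lies in $A_\sigma$.
\end{itemize}
All these centers, except $c_0$ and $T(c_0)$, are unmatched. An unqueried point $u$ \emph{extends} $\sigma$ if $S(T(u))\in A_\sigma$ and, in addition, $T(u)\notin B_\sigma$ or $u$ is an $S$-center. In that event, querying $u$ adds an unmatched center to $A_\sigma$ or $B_\sigma$.

While some point extends $\sigma$ with conditional probability at least $\eta$, query the first such point. Make at most $Q$ of these queries. For the final view $\sigma$, put
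\begin{align*}
\xi_c&=\pP[T(c)\in B_\sigma\mid\sigma]&&\text{for $S$-centers } c\notin A_\sigma,\\
\zeta_f&=\pP[T(f)=f\mid\sigma]&&\text{for } f\in F\setminus B_\sigma\text{ with }S(f)\in A_\sigma.
\end{align*}
The exploration of a matched center \emph{succeeds} if no point extends $\sigma$ with probability at least $\eta$ and $\sum\xi_c+\sum\zeta_f\le Q$. Otherwise it \emph{fails}. After a success we call $A_\sigma$ a \emph{region}.

Iterating $S\circ T$ from any element of $A_\sigma$ leads to the fixed point $c_0$ within $Q$ steps. Hence regions are disjoint. Membership in a region is a local event: follow $S\circ T$ for $Q$ steps and run the exploration of the center reached. Call a $T$-center $f$ \emph{free} if $S(f)$ lies in no region. This is also a local event.

Each query after the first finds an unmatched center with probability at least $\eta$. So the expected number of such queries is at most $1/\eta$ times the expected number of unmatched centers found. The sum $\sum\xi_c+\sum\zeta_f$ also counts unmatched centers that lead to $c_0$. Each center leads to at most one $c_0$. By Markov's inequality,
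\begin{equation}\label{eq:fail}
\sum_{c_0}\pP[\text{the exploration of $c_0$ fails}]\le\frac{\bar N}{\eta Q}+\frac{\bar N}Q=O(\eta)\bar N.
\end{equation}

\paragraph{Stars.}
An $S$-center $c$ is a \emph{child} of $f$ if $T(c)=f$ and $c\ne S(f)$. Children are unmatched. Given a view in which $T(f)=f$, we build the \emph{star} of $f$ as follows. While some unqueried $S$-center is a child with conditional probability at least $\eta$, query it. Make at most $Q$ queries. Let $\tau$ be the final view, and let $q_c=\pP[c\text{ is a child of }f\mid\tau]$ for every $S$-center $c$.
\begin{itemize}
\item Suppose that $q_c<\eta$ for all unqueried $c$ and $\sum q_c\le Q$. Then the star has one \emph{main move} $(A,\{f\})$, where $A$ is a sample with marginals $q_c$.
\item Otherwise the main move is $(\varnothing,\{f\})$. The star also has $J=\lceil1/\eta+\sum q_c/Q\rceil$ \emph{extra moves} $(A_i,\{f\})$, where each $A_i$ is a sample with marginals $q_c/J$.
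\end{itemize}
The main move claims each $p$ with probability $\pP[T(p)=f\mid\tau]$. Extra moves claim nothing.

Let $n_f$ be the expected number of children given the initial view. As in (\ref{eq:fail}), the second case has probability at most $2n_f/(\eta Q)$. The expected number of extra moves is therefore at most
\begin{equation}\label{eq:extra}
(1+1/\eta)\frac{2n_f}{\eta Q}+\frac{n_f}Q=O(\eta)\,n_f.
\end{equation}

\paragraph{The family.}
We perform the following experiments independently.

For each $f\in F$, test whether $f$ is a free $T$-center. If it is, build its star from the resulting view and add all its moves to the family.

For each $S$-center $c_0$, run its exploration. Suppose that it succeeds with view $\sigma$. Draw independent samples $A'$ and $B'$ with marginals $\xi_c$ and $\zeta_f$. For each $f\in B'$, independently build a star from the view $\sigma\wedge[T(f)=f]$. Add the extra moves of these stars to the family. Also add the \emph{root move}, which is the union of $(A_\sigma\cup A',B_\sigma)$ and the main moves of these stars. Every move has $|A|,|B|\le\Lambda$.

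It remains to define the claims of the root move. Fix $p$ and $\sigma$. Let $\Pi$ be the event that $S(T(p))\in A_\sigma$ and $T(p)\notin B_\sigma$. Put
$$\pi=\pP[\Pi\mid\sigma]<\eta,\qquad\pi_0=\pP[T(p)\in B_\sigma\mid\sigma]\le1-\pi.$$
Let $Z$ be the number of these stars that claim $p$. The star of $f$ is built and claims $p$ with probability $\pP[T(p)=f\mid\sigma]$. These events are pairwise nonpositively correlated. Thus $\E Z=\pi$ and
\begin{equation}\label{eq:Z}
1-\pi\le\Pr[Z=0]\le1-\pi+\pi^2.
\end{equation}
The root move claims $p$ if $Z\ge1$. If $Z=0$, it claims $p$ with probability $\pi_0/(1-\pi)$.

\subsection{Analysis of the Moves}
\begin{proof}[Proof of Lemma~\ref{lem:moves}]
We count closings with multiplicity, since different parts of a root move may close the same center. Associate an event $\mathcal E$ with each closing of $c$. This event is $\sigma$ if $c\in A_\sigma$. It is $\sigma\wedge[T(c)\in B_\sigma]$ if $c\in A'$. It is $\tau\wedge[c\text{ is a child of }f]$ for a closing in the star of $f$. Under $\mathcal E$, the center $T(c)$ is opened by the same move.

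For an unmatched $c$, either $T(c)$ is free or $S(T(c))$ lies in exactly one region. A matched $c$ is closed exactly when its exploration succeeds. Our choice of marginals thus gives, for every local $\phi$,
\begin{equation}\label{eq:decomp}
\E\sum_{\text{closings of }c}\pE[\phi\mid\mathcal E]=\pE\big[\phi\cdot\mathbf 1[c\text{ is unmatched or its exploration succeeds}]\big].
\end{equation}
Similarly, apart from extra moves, each $f$ is opened $\pP[T(f)=f]$ times in expectation. Finally, given a successful view $\sigma$ and an $S$-center $c\notin A_\sigma$,
\begin{equation}\label{eq:rare}
\E[\text{number of closings of $c$ in the root move}\mid\sigma]\le\pP[S(T(c))\in A_\sigma\mid\sigma]<\eta.
\end{equation}

\emph{Part (a).} Apart from extra moves, there are $k$ openings in expectation. By (\ref{eq:extra}), there are $O(\eta)\bar N$ extra moves. By (\ref{eq:fail}) and (\ref{eq:decomp}), there are at least $k-O(\eta)\bar N$ closings. The closings counted in (\ref{eq:rare}) are pairwise nonpositively correlated and concern unmatched centers. So at most $\eta\bar N$ closings are repetitions, in expectation. This bounds $\E\sum_m(|B|-|A|)$.

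A move with $|A|\ne|B|$ involves an unmatched center, is an extra move, or is the main move of a matched free center. By (\ref{eq:fail}) and (\ref{eq:extra}), the expected number of these moves is $O(\bar N)$.

\emph{Part (b).} The bound on closings is (\ref{eq:decomp}) with $\phi=1$. Stars of free centers claim $p$ a total of $\pP[T(p)\text{ is free}]$ times in expectation. Given $\sigma$, the root move claims $p$ with probability at most $\pi+\pi_0=\pP[S(T(p))\in A_\sigma\mid\sigma]$. These contributions add up to at most $1$.

\emph{Part (c).} Stars of free centers contribute at least $\pE[\gain_p\mathbf 1[T(p)\text{ is free}]]$. Now consider a root move, given $\sigma$. By (\ref{eq:Z}), with probability at least $\pi_0$ we have $Z=0$ and $p$ is claimed. Since all of $B_\sigma$ is open, this contributes at least $\pE[\gain_p\mathbf 1[T(p)\in B_\sigma]\mid\sigma]$.

A claim by a given star is the only one with conditional probability at least $1-\eta$. Hence the event $Z=1$ contributes at least $(1-\eta)\pE[\gain_p\mathbf 1_\Pi\mid\sigma]$. On $\Pi$ the center $T(p)$ is unmatched, so $\gain_p=O(w_p)$. Summing proves (c).

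\emph{Part (d).} Let $c=S(p)$. The bound on $\Phi_p$ follows from (\ref{eq:fall}) and (\ref{eq:decomp}) by assigning $p$ to $T(c)$. For the other bound, by (\ref{eq:decomp}) it suffices to show that, given a closing of $c$ and its event $\mathcal E$,
\begin{equation}\label{eq:goal}
\E\,\Delta_p^+(m)\le\pE[\loss_p+O(\eta)w_p\mid\mathcal E].
\end{equation}

I. Suppose that $c$ is unmatched under $\mathcal E$. Draw the values of $T$ that determine $\loss_p$ conditionally on $\mathcal E$, independently of the rest of the construction. In cases (i) and (iii), the open center $T(c)$ gives $\Delta_p^+(m)\le\loss_p$. In case (ii), $f=T(p)$ is matched, with partner $c'=S(f)\neq c$. The same bound holds if $f$ is opened or $c'$ stays open.

If $m$ is a root move and $c'\in A_\sigma$, then $c'=c_0$, so $f$ is opened. Otherwise we claim that $m$ closes $c'$ with probability at most $2\eta$. If $c$ is closed by a star, then $c'$ has marginal at most $\eta$ in the same sample. For an extra move this holds because $J\ge1/\eta$. For a main move, either $c'$ is unqueried and $q_{c'}<\eta$, or $\tau$ shows that $c'$ is matched and $q_{c'}=0$. All other ways in which a root move can close $c'$ have total probability below $\eta$ by (\ref{eq:rare}). By independence and nonpositive correlation, conditioning on the given closing of $c$ does not increase these probabilities. This proves the claim.

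If $c'$ is closed, we assign $p$ to $T(c)$ at cost $O(w_p)$. This proves (\ref{eq:goal}).

II. Suppose that $c$ is matched. Then $c=c_0$, $\mathcal E=\sigma$, and $m$ is the root move. Only cases (i) and (ii) occur, so $\ell(p,T(p))\le b_p$. If $Z\ge1$, assign $p$ to the center of a star that claims it. This contributes at most $\pE[\loss_p\mathbf 1_\Pi\mid\sigma]$.

If $Z=0$, independently draw the relevant values of $T$ conditionally on $\sigma\wedge\neg\Pi$. If $T(p)\in B_\sigma$, assign $p$ to it. Otherwise $S(T(p))\notin A_\sigma$, and we are in case (ii). By (\ref{eq:rare}), $S(T(p))$ is closed with probability below $\eta$. We use it if it is open, and use $T(c)$ if not. By (\ref{eq:Z}), the event $Z=0$ contributes at most
$$\pE[\loss_p\mathbf 1_{\neg\Pi}\mid\sigma]+\pi^2\,\pE[\loss_p\mid\sigma\wedge\neg\Pi]+O(\eta)\pE[w_p\mid\sigma].$$
To bound the middle term, note that $\loss_p\le\ell(p,T(c))+O(w_p)$ by (\ref{eq:fall}). The number $\ell(p,T(c))$ is determined by $\sigma$, and it is $O(w_p)$ on $\Pi$. Hence $\pi\,\ell(p,T(c))=O(\pE[w_p\mid\sigma])$. The middle term is thus $O(\eta)\pE[w_p\mid\sigma]$, and (\ref{eq:goal}) follows.
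\end{proof}

\subsection{Balancing the Moves}
\begin{proof}[Proof of Lemma~\ref{lem:many}]
We first bound the cost of closing a center without opening one. For an $S$-center $c$, let
$$\kappa_c=\min_{c'\in S(X)\setminus\{c\}}\ \sum_{p:\,S(p)=c}d(p,c')^z,$$
and let $c^*$ attain the minimum. If $c$ is unmatched, then $c'=S(T(c))\ne c$. Every $p$ in the cluster of $c$ is then unsettled and has $d(p,c')\le x+2d(c,T(c))\le3x+2y$. With $u_c=\pP[c\text{ is unmatched}]$, we get
$$\sum_cu_c\kappa_c\le5^z\bar W,\qquad\sum_cu_c=\bar N/2,\qquad\lambda:=\min_c\kappa_c=O(\bar W/K).$$
Apply local stability to the move $(\{c\},\{f\})$ with $\kappa_c=\lambda$. It shows that opening any one center $f$ gains at most $\lambda$. Hence $\sum_p\Delta_p^-(A,B)\le\lambda|B|$ for every move.

Give each move with $|A|\ne|B|$, taken together with its claims, a mass equal to its expected multiplicity in Lemma~\ref{lem:moves}. Add the \emph{deletions} $(\{c\},\varnothing)$ with masses $\theta u_c$. By (a), we can choose $\theta=O(\eta)$ with $2\eta\le\theta\le1$ so that the mass-weighted sum of $|B|-|A|$ is at most $-\eta\bar N$. The total mass $n_0$ satisfies $\eta\bar N\le n_0\le O(\bar N)$. Each center is closed with mass at most $2$, and each point is claimed with mass at most $1$.

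Sort the moves by $|B|-|A|$. Cut the mass into $M$ consecutive equal parts, and independently draw one move from each part. Put $t=M/n_0$. The ranges of $|B|-|A|$ in the parts have total length at most $2\Lambda$. So the drawn moves always satisfy
$$\sum(|B|-|A|)\le-t\eta\bar N+2\Lambda\le0,$$
provided that $M$ is a sufficiently large constant. We take $K\ge M/\eta^2$, so that $t\le\eta$.

Call the outcome \emph{good} if no center is closed by two drawn moves and, for every drawn deletion of a center $c$, no drawn move closes $c^*$. Given one draw, the other draws close any fixed center with probability at most $2t$. Hence the outcome is bad with probability at most $4M\Lambda t$. For a good outcome, the union of the drawn moves has $|B|\le|A|\le M\Lambda$. Local stability applies to it once $r\ge M\Lambda$.

We define an upper bound $U\ge0$ on the total loss of a good union. A drawn deletion of $c$ contributes $\kappa_c$. Any other drawn move $m$ contributes $\Delta_p^+(m)$ for each $p$, or $\Phi_p(m)$ if another draw closes the center that serves $p$ after $m$. We also define a lower bound $V$ on the total gain. It is the sum of $\Delta_p^-(m)$ over pairs for which $m$ is the only draw that claims $p$.

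For good outcomes $U\ge V$, and always $V\le M\Lambda\lambda$. Thus $\E[U-V]\ge-4M^2\Lambda^2\lambda t$. For a move $m$ of Lemma~\ref{lem:moves}, put
$$\Psi(m)=\sum_p\big((1-2t)\Delta_p^+(m)+2t\,\Phi_p(m)\big)-\sum_{p\text{ claimed by }m}\Delta_p^-(m).$$
Given one draw, the other draws claim any fixed point with probability at most $t$. Therefore
$$\frac{\E[U-V]}t\le\theta\sum_cu_c\kappa_c+\E\sum_{m:\,|A|\ne|B|}\Psi(m)+tn_0\Lambda\lambda,$$
where the middle sum is over the family of Lemma~\ref{lem:moves}. Moves with $|A|=|B|$ have $\Psi(m)\ge\sum_p\Delta_p(m)\ge0$, so we may include them in that sum. Parts (c) and (d) now give
$$\pE H+O(\eta)\bar W\ge-5M^2\Lambda^2\lambda\ge-O(M^2\Lambda^2/K)\,\bar W.$$
Choose $\eta$ small in terms of $\eps$, which fixes $\Lambda$ and $M$. Then choose $K$ large.
\end{proof}

\section{Lower Bounds}\label{sec:hard}
Both reductions use the standard encoding of a covering problem by \emph{facilities} and \emph{clients}~\cite{GK}. Here the facilities must be clustered as well. We arrange them in groups of diameter $\rho<2/\alpha$, with one optimal center in each group.

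\subsection{Locally Stable Instances}
\begin{proof}[Proof of Theorem~\ref{thm:localhard}]
Since $\alpha<\alpha_z$, there is a rational $\rho\in(1,2/\alpha)$ with $(1+\rho)^z>2a-1$. We reduce from 3-dimensional matching with three parts of size $n$, where each element lies in one, two, or three triples. This problem is NP-complete~\cite{GJ}.

Let $P$ be a large constant. Create a facility $(\tau,i)$ for each triple $\tau$ and $i\in\mathbb Z_P$. Create a client $(u,i,j)$ for each element $u$ and $i,j\in\mathbb Z_P$. If $\tau_1,\tau_2,\tau_3$ are the triples containing $u$, join this client by unit edges to $(\tau_1,i)$, $(\tau_2,j)$, and $(\tau_3,i+j)$, omitting triples that do not exist. Join $(\tau,i)$ and $(\tau',i)$ by an edge of length $\rho$ if $\tau$ and $\tau'$ have the same first element. Let $d$ be the shortest path metric truncated at $3$, and let $k=nP$.

Each facility is adjacent to $m=3P$ clients, and there are $km$ clients. Two facilities share at most three clients. If $k$ facilities cover all clients, they cover each exactly once. Their indicator functions then satisfy $\chi_{\tau_1}(i)+\chi_{\tau_2}(j)+\chi_{\tau_3}(i+j)=1$ for all $i,j$. Summing with one argument fixed shows that each $\chi_\tau$ is constant. So these covers correspond to perfect matchings.

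In a cover, each client pays $1$ and each facility other than a center pays $\rho^z$. Every other set of $k$ facilities costs more. A solution with $j\ge1$ clients as centers saves $O(j)$ but leaves at least $j(m-1)$ clients at distance at least $2$. For large $P$, it also costs more. Thus, if a matching exists, the optimal solutions are exactly the covers, and an optimal clustering yields a matching. Covers are proximal because $\alpha<1+\rho$ and $\alpha\rho<2$.

We check local optimality of a cover under an arbitrary $\alpha$-perturbation. Consider a move with $|B|\le|A|=t$, where $1\le t\le r$. We may assume that $B$ contains no current center. Let $t'$ be the number of facilities in $B$. A point can gain only from a new center at original distance less than $2$. So the total gain is at most $t'm(a-1)+O(t)$.

For $c\in A$, all but $O(r)$ of its clients lie outside $B$, are adjacent to no new facility, and share no facility other than $c$ with a client in $B$. These clients now pay at least $2^z$. They pay at least $(1+\rho)^z$ if $B$ contains no client of $c$, which holds for at least $t'$ centers of $A$. The cost therefore increases by at least
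$$m\big(t'((1+\rho)^z-2a+1)+(t-t')(2^z-a)\big)-O(rt).$$
This is positive for large $P$.
\end{proof}

\subsection{Perturbation Resilient Instances}
We need a label cover instance in which wrong labels rarely agree, even when there are few of them. We obtain it from standard arithmetization and curve aggregation~\cite{ALMSS}, taking care that the proof string is unique.

We use the low-degree test of Arora and Sudan~\cite{AS} in the following form. For every $\delta>0$ there are $\delta',C>0$ such that the following holds when $|\FF|\ge C(Dm)^C$. Suppose that $f:\FF^m\to\FF$ has average agreement at least $\delta$ with its best degree-$D$ approximation on a random line. Then $f$ has agreement at least $\delta'$ with some polynomial of total degree at most $D$.

\begin{lemma}\label{lem:lc}
Fix an integer $s$. Given a 3CNF formula of size $n$, we can construct in time $2^{\operatorname{polylog}n}$ a field $\FF$ of size $\operatorname{polylog}n$, a biregular multigraph between sets $V$ and $Y$, and a set of labels for each $v\in V$. A label of $v$ assigns an element of $\FF$ to each edge at $v$. If the formula has exactly one satisfying assignment, the following hold.
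\begin{enumerate}
\item There is a function $g^*:Y\to\FF$ from which the assignment can be read off. Every $v$ has a \emph{correct} label, which assigns $g^*(y)$ to each edge $(v,y)$.
\item Take any set of $\tau|V|$ other (\emph{wrong}) labels, at most $3s$ per vertex. Let $n_y(b)$ be the expected number of them that assign $b$ to a random edge at $y$. Then, uniformly over such sets as $n\to\infty$,
$$\E_y\Big[n_y(g^*(y))+\sum_{b\in\FF}n_y(b)^2\Big]\le o(1)\,\tau.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Index the variables by $\{0,1\}^h$ with $h=\lceil\log_2 n\rceil$. Fix unused variables by unit clauses, and add a clause $v\vee\bar v\vee\bar v$ for every variable $v$. Put $m=3h+3$. Let $\FF$ be a prime field of size $q=h^{\Theta(1)}$ with a sufficiently large exponent.

Write $x\in\FF^m$ as $(x^1,x^2,x^3,b_1,b_2,b_3)$. Let $\chi(x)$ be the multilinear extension of the indicator that the formula has the clause forbidding the values $b_i$ at the variables $x^i$. Define $(I_jf)(x)=(1-x_j)f(x|_{x_j=0})+x_jf(x|_{x_j=1})$.

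Let $Y=\FF^{m+1}$. For $g:Y\to\FF$, put $g_i(x)=g(i,x)$ and $A(x^1)=g_0(x^1,0,\dots,0)$. Let $e_0,\dots,e_{m+1}$ be the Lagrange basis on $\{0,\dots,m+1\}$. Consider the following identities, for $1\le j\le m$:
\begin{gather*}
g(u,x)=\sum_ie_i(u)g_i(x),\qquad g_0(x)=A(x^1),\qquad g_0=I_jg_0,\\
g_1(x)=\chi(x)\prod_{i=1}^3(A(x^i)-b_i),\qquad g_{j+1}=I_jg_j,\qquad g_{m+1}=0.
\end{gather*}
They say that $A$ is multilinear, that $A$ determines $g$, and that $g_1$ vanishes on the Boolean cube. So their solutions correspond bijectively to satisfying assignments. Let $g^*$ be the unique solution. It has degree $O(h)$. Checking the identities at one point $\xi\in Y$ reads $O(h)$ values of $g$. By the Schwartz--Zippel lemma, a polynomial $g\ne g^*$ of degree at most $D$ passes at a random $\xi$ with probability $O((D+h)/q)$.

Let $\gamma_\xi$ be a curve of degree $O(h)$ through the points read at $\xi$. A vertex of $V$ is a triple $v=(\xi,y_1,y_2)\in Y^3$. For each $\omega=(t,u_1,u_2)\in\FF^3$ with $u_2\ne0$, it has an edge to
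$$v(\omega)=\gamma_\xi(t)+u_1y_1+u_2y_2.$$
The graph is biregular. The labels of $v$ are the polynomials in $\omega$ of degree at most $D=O(h^2)$ whose values on the curve $u_1=u_2=0$ pass the check at $\xi$. The correct label is $g^*\circ v$. A wrong label agrees with it on an $O(D/q)$ fraction of the edges. This bounds $\E_yn_y(g^*(y))$.

If $(u_1,u_2)$ and $(u_1',u_2')$ are linearly independent, then $v(\omega)$ and $v(\omega')$ are independent and uniform for a random $v$. Hence the normalized second singular value of the graph is at most $q^{-1/2}$. It follows that
$$\E_y\sum_bn_y(b)^2\le\E_y\Big(\sum_bn_y(b)\Big)^2\le\tau^2+3s\tau/q.$$
It now suffices to show that the left side is also $o(1)$. It is at most $3s\,\E_yn_y(f(y))$, where $f(y)$ maximizes $n_y$. Split the labels into $3s$ families with at most one label $P_v$ per vertex. We show that for each family, $\Pr_{v,\omega}[P_v(\omega)=f(v(\omega))]=o(1)$.

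Fix $\delta>0$ and take $\delta'$ from the low-degree test. The exponent in its field-size requirement does not depend on $\delta$, so the test applies for large $n$. By inclusion--exclusion, only $O(1/\delta')$ polynomials of degree at most $D$ have agreement at least $\delta'/2$ with $f$. Call this list $\mathcal L$. Obtain $f'$ by choosing new random values wherever $f$ agrees with a member of $\mathcal L$. There are at most $q^{(D+1)^{m+1}}=e^{o(|Y|)}$ polynomials of degree at most $D$. By the Chernoff and union bounds, for some choice of $f'$ none of them has agreement $\delta'$ with $f'$.

Varying $u_1$ traces a random line, apart from a negligible chance that $y_1=0$. So the low-degree test gives $\Pr[P_v(\omega)=f'(v(\omega))]\le\delta+o(1)$. It remains to bound $\Pr[P_v(\omega)=g(v(\omega))]$ for $g\in\mathcal L$. If $P_v\ne g\circ v$, these polynomials agree on an $O(Dh/q)$ fraction of the edges. If $P_v=g\circ v$, then $g\ne g^*$ and $g$ passes at $\xi$, which has probability $o(1)$. Since $\delta$ was arbitrary, the lemma follows.
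\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For the first statement, choose a rational $\rho\in[1,2/\alpha)$ close to $2/\alpha$, and let only facilities be admissible centers. For the second, take $\rho=1$ and $F=X$. In both cases the hypothesis gives
$$\kappa:=\frac{(1+\rho)^z-a}{a-1}>e-1.$$
Apply Lemma~\ref{lem:lc} with a large constant $s$ to a uniquely satisfiable formula.

We use Feige's partition gadget~\cite{Fei}. The facilities are the labels, and $k=|V|$. A client consists of a point $y\in Y$, a sequence of $s$ edges at $y$ with other endpoints $v_1,\dots,v_s$, and a function $\psi:\FF\to\{1,\dots,s\}$. A label of $v_i$ \emph{covers} the client if it assigns to the $i$-th edge a value $b$ with $\psi(b)=i$. Exactly one correct label covers each client. We take the same large number of copies of every client.

A client is at distance $1$ from the labels that cover it and $1+\rho$ from the other labels. Two labels of the same vertex are at distance $\rho$. All other distances between distinct points are $2$. This is a metric.

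Consider a set of $k$ centers that omits $\tau|V|\ge1$ correct labels. It contains at most $\tau|V|$ wrong labels. Let $C$ be the fraction of clients covered by a chosen wrong label. Let $U$ be the fraction covered by no chosen label. We claim that
\begin{equation}\label{eq:cover}
\kappa U-C\ge\Omega(\tau).
\end{equation}

Fix $y$ and the $s$ edges, and let $U',C'$ be the corresponding fractions over $\psi$. Let $\phi$ be the fraction of the $v_i$ whose correct label is omitted. Let $\theta$ be the average number of chosen wrong labels at $v_1,\dots,v_s$. Over the choice of $y$ and the edges, $\E\phi=\tau$ and $\E\theta\le\tau$. Put $\delta=\min\{1,(\kappa+1-e)e^{-3}/2\}$. We show that usually
\begin{equation}\label{eq:edge}
\kappa U'-C'\ge(1+\delta)\phi-\theta.
\end{equation}
This is trivial if $\theta\ge3$. If $\theta<3$, each $v_i$ has fewer than $3s$ chosen wrong labels. Say that there is a \emph{collision} if one of these labels assigns $g^*(y)$ to its edge, or two at different positions assign the same value. By Lemma~\ref{lem:lc}, the probability that $\theta<3$ and there is a collision is $o(\tau)$.

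Without a collision, the relevant values of $\psi$ are independent. Hence
$$\kappa U'-C'\ge(\kappa\phi+1)(1-1/s)^{s\theta}-1.$$
By linearity it suffices to compare this with (\ref{eq:edge}) at $\phi=0$ and $\phi=1$. The first case is Bernoulli's inequality. The second holds for large $s$, because $(\kappa+1)e^{-\theta}\ge e^{1-\theta}+2\delta\ge2-\theta+2\delta$. When (\ref{eq:edge}) fails, it fails by at most $3$. Averaging proves (\ref{eq:cover}).

Now take any $\alpha$-perturbation, and compare the chosen centers with the set of correct labels. Set aside the facilities and the at most $k$ clients that are centers. A client counted in $U$ loses at least $(1+\rho)^z-a$. A client counted in $C$ gains at most $a-1$. Other clients do not gain. The cost therefore increases by at least
$$(a-1)(\kappa U-C)\cdot\#\text{clients}-O(\#\text{facilities}).$$
Since $\tau\ge1/|V|$, quasi-polynomially many copies of the clients make this positive.

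So the correct labels are the unique optimal center set under every $\alpha$-perturbation. Each point keeps its unique nearest center, because $\alpha<1+\rho$ and $\alpha\rho<2$. The instance is therefore $\alpha$-perturbation resilient. Its optimal clustering reveals the correct labels, and hence the satisfying assignment. The randomized reduction of Valiant and Vazirani~\cite{VV} from SAT to uniquely satisfiable formulas completes the proof.
\end{proof}

\end{document}
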